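\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\ed}{\mathsf{ED}}
\newcommand{\lcs}{\mathsf{LCS}}
\newcommand{\polylog}{\mathsf{polylog}}
\newcommand{\DP}{\mathsf{DP}}
\newcommand{\jump}{\mathsf{jump}}
\newcommand{\E}{\mathbb{E}}

\title{Approximating Edit Distance in Almost-Linear Time\\ and Polylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much time and space are needed together to approximate the edit distance (ED) of two strings of length $n$. Cheng, Jin, Li and Zheng gave a $(1+o(1))$-approximation with $\polylog(n)$ space and $n^{7+o(1)}$ time, and asked whether polylogarithmic space is compatible with quadratic or subquadratic time. A recent preprint of OpenAI gives a $(1+\eps)$-approximation in $n^{1+o(1)}$ time, using at least linear space.

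We show that both bounds can be met at once. We give a randomized algorithm that computes a $(1+\eps)$-approximation of ED in $n^{1+o(1)}$ time with $\polylog(n)$ bits of space, for every constant $\eps>0$ and even for $\eps=(\log n)^{-o(1)}$. The algorithm outputs the edit operations themselves and needs only $\polylog(n)$ random bits. Within the same bounds it finds a common subsequence that is shorter than the longest one by at most $\eps n$.

The algorithm follows the refinement strategy of OpenAI, rebuilt so that no large table is ever stored and every estimate is backed by an alignment. As a first step, we show how to run the algorithm of Andoni, Krauthgamer and Onak in polylogarithmic space.
\end{abstract}

\section{Introduction}

Comparing two strings is one of the oldest tasks in algorithm design. This paper concerns two standard ways of doing it.
\begin{description}
\item[Edit distance:] $\ed(x,y)$ counts the fewest single-symbol insertions, deletions and substitutions that turn $x$ into $y$.
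\item[Longest common subsequence:] $\lcs(x,y)$ is the largest length of a string that can be obtained from each of $x$ and $y$ by deleting symbols.
\end{description}
For strings of length $n$, dynamic programming solves both problems in $O(n^2)$ time with $O(n)$ words of memory \cite{Hir75}. On long inputs either bound can be the obstacle, and each has its own line of work.

A truly subquadratic exact algorithm would refute the Strong Exponential Time Hypothesis \cite{BI15,ABW15}, so work on the running time has concentrated on approximation. Andoni, Krauthgamer and Onak \cite{AKO10} approximate ED within $(\log n)^{O(1/\delta)}$ in $n^{1+\delta}$ time. A constant factor was first reached in truly subquadratic time \cite{CDGKS18}, and later in $n^{1+\delta}$ time \cite{AN20}. Mao and Rubinstein \cite{MR26} obtained the factor $1+\eps$ in time $n^2/2^{\log^{\Omega(1)}n}$. A preprint of OpenAI \cite{OAI26} then obtained it in expected time $n^{1+o(1)}$, for every fixed $\eps$. That algorithm uses at least linear space.

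The small space algorithms are much slower. Cheng, Jin, Li and Zheng \cite{CJLZ20} gave a deterministic $1+O(1/\log\log n)$ approximation with $O(\log^4n/\log\log n)$ bits in $n^{7+o(1)}$ time, and a $1+\eps$ approximation with $\tilde O(n^\delta)$ bits in $\tilde O(n^2)$ time. No setting of their parameters is subquadratic. Chakraborty, Das and Kouck\'y \cite{CDK19} obtain a constant factor in subquadratic time, with space only slightly below linear. For exact computation, Kiyomi, Horiyama and Otachi \cite{KHO20} use $O(n^3)$ time and $n/2^{\Omega(\sqrt{\log n})}$ space.

The first open problem in \cite{CJLZ20} asks, among other things, whether polylogarithmic space can be combined with quadratic or subquadratic time, and whether the factor can then remain $1+\eps$. The second asks what randomness can add. We show that with randomness, polylogarithmic space and the factor $1+\eps$ can be had in almost-linear time.

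\begin{theorem}\label{thm:ed}
Let $x,y$ be strings of length at most $n$, and let $(\log n)^{-1/1000}\le\eps<1$. There is a randomized algorithm that, with probability at least $1-1/n$, outputs a sequence of at most $(1+\eps)\ed(x,y)$ edit operations turning $x$ into $y$. It uses $\polylog(n)$ bits of space and $\polylog(n)$ random bits, and its worst-case running time is
\[
n^{1+O\left(\frac{\log(\eps^{-1}\log\log n)}{\log\log n}\right)}.
\]
In particular, the time is $n^{1+o(1)}$ whenever $\eps\ge(\log n)^{-o(1)}$.
\end{theorem}

Any multiplicative approximation must decide whether $x=y$, so it needs $\Omega(n)$ time. The time in Theorem~\ref{thm:ed} is therefore optimal up to the $o(1)$ in the exponent. To our knowledge, no previous algorithm was known to achieve even a constant factor in truly subquadratic time and $n^{o(1)}$ space. For LCS we obtain the following.

\begin{theorem}\label{thm:lcs}
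With the same probability and resource bounds, one can output a common subsequence of $x$ and $y$ of length at least $\lcs(x,y)-\eps\,(n-\lcs(x,y))$.
\end{theorem}

Thus LCS has a $(1-o(1))$-approximation in almost-linear time and polylogarithmic space whenever it is $\Omega(n)$.

\begin{remark}
The power of $\log n$ in the space bound is an absolute constant, independent of $\eps$ and of the alphabet. We have not tried to optimize it. The hidden constants are very large, so the results are asymptotic.
\end{remark}

\paragraph{Closest earlier work.}
The plan of our algorithm is that of \cite{OAI26}, and the following ideas come from there.
\begin{itemize}
\item Start from the estimate of \cite{AKO10} and improve it repeatedly.
\item Average preliminary estimates to obtain weights, and use a telescoping variance to confine the alignment to a narrow band. This builds on the multiscale deviation of \cite{MR26}.
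\item Choose within the band by entropy-regularized online prediction, and compare nearby subproblems through shared samples.
\item Count separately the recursive calls that stay with the current estimate and those that go to an earlier one.
\end{itemize}
As presented, the algorithm of \cite{OAI26} is far from small space. Its initial estimate uses arrays as long as the distance, and it keeps a sorted copy of $y$. Its table entries have their own random bits, and its grids have superpolylogarithmic size. We remove these four obstacles. We also arrange the refinement so that no estimate falls below the true cost, which lets us output an alignment where \cite{OAI26} outputs a number. No result of \cite{OAI26} is used as a black box, and we prove everything we need from it.

\subsection{Technical Overview}

The recursion of \cite{CJLZ20} cuts $x$ into $M$ blocks and tries at least $M$ positions in $y$ for each block. It needs little space because it stores only the current branch. It needs at least quadratic time because each of its $H=\log_Mn$ levels makes at least $M^2$ calls.

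We keep a recursion of this shape, with $M\approx(\log n)^{1/16}$, but we define a sequence of better and better estimates. An estimate may call earlier estimates $\polylog(n)$ times. It may call itself on the blocks only $M^{1+o(1)}$ times. If the sequence has length $o(H)$, then the total number of calls is $n^{1+o(1)}$. Nothing is memoized, and a value that is needed twice is computed twice.

\subsubsection{A Coarse Approximation}

The first estimate is the tree distance of \cite{AKO10}, which is usually computed with an array of shifts at each sampled node. We replace the array by a recursive threshold test. To test a node against a threshold $t$, we count the children whose values exceed each smaller threshold $\theta$. This count is needed at only about $t/\theta$ shifts, and at each of them it suffices to sample about a $\theta/t$ fraction of the children. The two factors cancel. Scanning the shifts in order then takes one counter per threshold.

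The resulting approximation factor $A$ is superpolylogarithmic, so we cannot afford grids whose size depends on $A$. We therefore maintain a stronger guarantee: moving the endpoints of a subproblem by $\delta$ adds only $O(\delta)$, instead of $A\delta$, to the upper bound on its estimate. This allows all later rounding to use grids of polylogarithmic size.

\subsubsection{Edit Distance}

One stage reduces $A$ by a large factor, using $T=o(H)$ passes. In pass $p$, a node can always run a full dynamic program on its children's values from pass $p-1$. Improvements then climb only one level per pass, which is too slow. To avoid the delay, the node guesses where the alignment crosses the block boundaries and evaluates that one guess in pass $p$ itself.

At most nodes, the right guess lies in a narrow \emph{tube} that can be computed in advance. The tube offers each child a \emph{cell} of nearly identical subproblems. Online prediction makes good guesses if, in every pass, the estimates within a cell are close to each other.

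We enforce this closeness directly. Each cell has one shared upper bound, found by sampling, and its individual estimates are clamped to a short interval below that bound. The clamp is unlikely to hurt if the interval grows slightly from each level to the next. Once in a while we accept a delay of one pass, which resets the interval.

Sampling only selects which candidate to evaluate, so a bad sample cannot cause an underestimate. The remaining error is bounded by linearity of expectation. Hence all subproblems on one level can use the same random bits, and there are few enough of them to store.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:seed} gives the coarse approximation. Sections~\ref{sec:ed} and~\ref{sec:lcs} prove Theorems~\ref{thm:ed} and~\ref{thm:lcs}, and Section~\ref{sec:open} lists open problems. The tools adapted from earlier work are proved in Appendix~\ref{app}.

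\section{Preliminaries}\label{sec:prelim}

We work on a word RAM with read-only input and write-only output. Symbols are accessed only through equality tests. We write $\log$ for the base two logarithm and assume that $n$ exceeds a suitable absolute constant.

\textbf{Edit Distance.} An \emph{alignment} reads $x$ and $y$ from left to right. Each step deletes a symbol of $x$, inserts a symbol of $y$, or pairs the next two symbols. Deletions and insertions cost $1$. A pair costs $0$ if its symbols are equal and $\tau$ otherwise. Let $d(x,y)$ be the least cost of an alignment. For $\tau=1$ this is $\ed(x,y)$.

\textbf{Longest Common Subsequence.} For $\tau=2$ we have $d(x,y)=|x|+|y|-2\lcs(x,y)$. All of our arguments apply to both values of $\tau$.

\textbf{Parameters.} Let $M$ be the largest power of two that is at most $(\log n)^{1/16}$, and put $H=\lceil\log_Mn\rceil$ and $N=2M^H$. Let $\ell$, $P$ and $T_0$ be the least powers of two that are at least $\max\{1/\eps,\log\log n\}$, $\log^3n$ and $\sqrt H$, respectively. Set
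\[
T=\lceil H/\ell^3\rceil,\qquad J=\ell^5,\qquad \kappa=\ell^{-2},\qquad \lambda=\ell^{-17},\qquad \eta=\frac{\kappa\lambda^2}{12M}.
\]
Since $H=\Theta(\log n/\log\log n)$ and $\ell\le2(\log n)^{1/1000}$, we have
\begin{equation}\label{eq:params}
\eta\ge H^{-1/8},\qquad \ell^5\le H^{1/8},\qquad MH/P\le\ell^{-5}.
\end{equation}

We implicitly append $M^H-|x|$ copies of a new symbol to both strings, so that $|x|=M^H$ and $|y|\le N$. This does not increase the distance. Conversely, erasing the new symbols from an alignment does not increase its cost, and can be done on the fly.

\textbf{The Alignment Graph.} A \emph{shift} is an integer in $[-N,N]$. The vertices of the graph are the pairs $(i,a)$ with $0\le i\le|x|$ and $a$ a shift. Such a pair stands for position $i$ in $x$ and position $i+a$ in $y$. The edges are:
\begin{itemize}
\item \emph{horizontal} edges $(i,a)\to(i,a\pm1)$ of cost $1$;
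\item \emph{deletion} edges $(i-1,a)\to(i,a-1)$ of cost $1$;
\item \emph{diagonal} edges $(i-1,a)\to(i,a)$, of cost $0$ if $1\le i+a\le|y|$ and $x_i=y_{i+a}$, and of cost $\tau$ otherwise.
\end{itemize}
Paths may move backward in $y$. The next lemma, whose argument also appears in \cite{OAI26}, shows that this is harmless.

\begin{lemma}\label{lem:walk}
The distance from $(0,0)$ to $(|x|,|y|-|x|)$ is $d(x,y)$. A path between these vertices, given edge by edge, can be turned into an alignment of no larger cost using $O(\log n)$ bits and constant time per edge.
\end{lemma}

\begin{proof}
Every alignment is such a path. Conversely, follow the position $i+a$ along a path. It goes from $0$ to $|y|$ in steps of $-1$, $0$ or $1$. Call an edge \emph{fresh} if it brings this position to a value in $\{1,\dots,|y|\}$ for the first time. Turn fresh diagonal edges into pairs and fresh horizontal edges into insertions. Turn all other edges that advance $i$ into deletions, and drop the rest. The result is an alignment.

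Only diagonal edges that are not fresh can become more expensive, by at most $1$ each. The number of forward steps that are not fresh equals the number of backward steps. Each backward step had cost $1$ and was dropped.
\end{proof}

\textbf{States and Tables.} Cut $x$ recursively into $M$ equal blocks. The resulting intervals are the \emph{nodes} of a tree of height $H$, whose leaves have height $0$. For an interval $I=(i,i']$ and shifts $a,b$, the \emph{state} $s=(I,a,b)$ has \emph{cost} $c(s)$, the distance from $(i,a)$ to $(i',b)$. We put $z(s)=b-a$. For $r=(I,a',b')$ we put $\|s-r\|=|a-a'|+|b-b'|$.

The total change of shift along a path is at most its cost, and horizontal edges can be added at either end. Hence
\begin{equation}\label{eq:basic}
|z(s)|\le c(s)\le c(r)+\|s-r\|.
\end{equation}
At a leaf, $c(s)\le|z(s)|+2$, and $c(s)$ can be found by trying $O(|z(s)|+1)$ edges. For a leaf state define $\bar c(s)=c(s)$ if $|z(s)|\le2/\kappa$, and $\bar c(s)=|z(s)|+2$ otherwise. It can be computed in $O(\ell^2)$ time, and $c\le\bar c\le c+\kappa\bar c$.

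A \emph{table} is a function on the states of the nodes. Tables are never stored, only evaluated.

\begin{definition}\label{def:table}
An \emph{$A$-table} is a table $U$ with integer values at most $15N$ that equals $\bar c$ at the leaves and satisfies
\[
c(s)\le U(s)\le A\,c(r)+24\|s-r\|
\]
for all states $s,r$ of the same node.
\end{definition}

Taking $r=s$ shows that an $A$-table is an $A$-approximation. Our goal is to evaluate a $(1+1/\ell)$-table at the root.

\section{A Coarse Approximation}\label{sec:seed}

\subsection{Some Tools from \cite{AKO10}}

Let $B$ be the least power of two that is at least $2^{(\log\log n)^2}$. In this section only, an interval $I$ whose length is a power of two greater than $1$ is cut into $\min\{B,|I|\}$ equal parts $I_i$. Define
\[
G(I,a)=\min_{a'}\Big(2|a-a'|+\sum_iG(I_i,a')\Big),
\]
where $a'$ ranges over all shifts. If $|I|=1$, the sum is replaced by the cost of the diagonal edge across $I$ at shift $a'$. This is a version of the tree distance of \cite{AKO10}.

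\begin{lemma}\label{lem:ako}
The function $G(I,\cdot)$ is $2$-Lipschitz and at most $2|I|$. For all shifts $a,b$,
\[
c(I,a,a)\le G(I,a)\le(2+2B\log N)\,c(I,a,b).
\]
\end{lemma}

The proof is in Appendix~\ref{app}.

\subsection{Space Efficient Algorithm for the Tree Distance}

Let $\mu=1/(100\log N)$ and $q=1+\mu$. Algorithm~\ref{alg:test} compares $G(I,a)$ with a threshold $t$, which is always an integer power of $q$. Its first line is easy to carry out. If $|I|=1$, then $G(I,a)$ is the cost of one diagonal edge. If $t<1$, the question is whether all diagonal edges across $I$ at shift $a$ are free. If $t\ge2|I|$, the answer is yes.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{An interval $I$, a shift $a$ and a threshold $t$.}
\lIf{$|I|=1$ or $t<1$ or $t\ge2|I|$}{accept exactly when $G(I,a)\le t$, and stop}
let $\Theta$ be the set of powers of $q$ in $[\mu t/B,\,4t]$\;
for $\theta\in\Theta$, let $g_\theta=\max\{1,\lfloor\mu\theta\rfloor\}$ and $m_\theta=\lceil B\theta|\Theta|/(\mu t)\rceil$\;
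\ForEach{shift $a'$ with $|a'-a|\le t$ and $g_{\min\Theta}\mid a'-a$, in increasing order}{
  \ForEach{$\theta\in\Theta$}{
    round $a'$ toward zero to a multiple $a_\theta$ of $g_\theta$\;
    if $a_\theta$ is new, compute an estimate $\hat\nu_\theta$ of the number $\nu_\theta$ of parts $I_i$ for which $\textbf{Test}(I_i,a_\theta,\theta)$ rejects\;
  }
  \lIf{$2|a-a'|+\mu\sum_\theta\theta\hat\nu_\theta\le t$}{accept and stop}
}
reject\;
\caption{\textbf{Test}}\label{alg:test}
\end{algorithm}

The estimate $\hat\nu_\theta$ is the median of $O(\log n)$ independent trials. A trial runs the test on $m_\theta$ pairwise independent uniform parts and scales up the count. The parts are generated one at a time from a seed of $O(\log n)$ bits. We store one seed for each trial number and each length $|I|$, and use it in all calls of that length.

\begin{lemma}\label{lem:test}
With probability at least $1-n^{-2}$, every call of \textbf{Test} accepts if $G(I,a)\le t/2$ and rejects if $G(I,a)>2t$. A call takes $|I|\cdot2^{O(H)}$ time and $\polylog(n)$ space.
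\end{lemma}

\begin{proof}
Fix the seeds for lengths below $|I|$. This fixes every $\nu_\theta$. One trial is unbiased and has variance at most $B\nu_\theta/m_\theta\le\mu\nu_\theta t/(\theta|\Theta|)$. By the AM-GM and Chebyshev inequalities, it satisfies
\begin{equation}\label{eq:count}
|\hat\nu_\theta-\nu_\theta|\le\mu\nu_\theta+\frac t{\theta|\Theta|}
\end{equation}
with probability at least $3/4$. There are polynomially many tuples $(I,a_\theta,t,\theta)$. So with probability at least $1-n^{-2}$, all medians satisfy \eqref{eq:count}. Assume this holds.

Let $j=\lceil\log_B|I|\rceil$ and $f_j=(1+5\mu)^j(1+7\mu)^j\le2$. We show by induction on $j$ that the test accepts if $G\le t/f_j$ and rejects if $G>f_jt$. This is clear in the cases of the first line.

Otherwise, fix $a'$ and put $G_i=G(I_i,a')$ and $f=(1+5\mu)f_{j-1}$. Rounding $a'$ to $a_\theta$ changes $G_i$ by at most $2\mu\theta$. By induction, part $i$ therefore rejects if $\theta<G_i/f$ and accepts if $\theta\ge fG_i$. For $X>0$, the sum of $\mu\theta$ over all powers $\theta<X$ of $q$ lies in $[X,qX)$. Hence $\Xi=\mu\sum_\theta\theta\nu_\theta$ satisfies
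\[
\min\Big\{\frac1f\sum_iG_i,\ 4t\Big\}-2\mu t\ \le\ \Xi\ \le\ qf\sum_iG_i.
\]
By \eqref{eq:count}, its estimate $\mu\sum_\theta\theta\hat\nu_\theta$ has error at most $\mu\Xi+\mu t$.

Suppose the test accepts at $a'$. Then the minimum above is not $4t$, and
\[
2|a-a'|+\frac{1-\mu}f\sum_iG_i\le(1+3\mu)t.
\]
This gives $G(I,a)\le(1+7\mu)ft=f_jt$.

Suppose instead that $G(I,a)\le t/f_j$. Round the optimal shift toward $a$, to a shift $a'$ that the algorithm scans. It moves by at most $q\mu^2t/B$, so $2|a-a'|+\sum_iG_i\le G(I,a)+\mu t$. The quantity tested at $a'$ is at most
\[
q^2f\big(G(I,a)+\mu t\big)+\mu t\le\frac{q^2t}{1+7\mu}+4\mu t\le t,
\]
so the test accepts.

For the running time, $|\Theta|=\polylog(n)$ and the scan has $O(B/\mu^2)$ steps. The shift $a_\theta$ takes $O(t/(\mu\theta))$ values, each of which causes $O(m_\theta\log n)$ calls. Since $m_\theta\le2B\theta|\Theta|/(\mu t)$, there are $B\cdot\polylog(n)$ calls in all. The total time is $(B\cdot\polylog(n))^{j+1}=|I|\cdot2^{O(H)}$, because $j=O(\log n/(\log\log n)^2)$. Each level of the recursion stores $O(|\Theta|)$ numbers.
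\end{proof}

\begin{lemma}\label{lem:seed}
Using $\polylog(n)$ random bits, we can define a table $U_0$ that, with probability at least $1-n^{-2}$, is an $O(B\log n)$-table and satisfies $U_0\ge2c$ at all inner nodes. An entry at height $h$ can be evaluated in $M^h2^{O(H)}$ time and $\polylog(n)$ space.
\end{lemma}

\begin{proof}
Let $U_0=\bar c$ at the leaves. For $s=(I,a,b)$ at an inner node, let $\hat G=0$ if $G(I,a)=0$. Otherwise let $\hat G=2t$, where $t\ge1$ is the least threshold that \textbf{Test} accepts. By Lemma~\ref{lem:test}, $G\le\hat G\le5G$.

Put $U_0(s)=\lceil2\hat G\rceil+2|z(s)|$. By Lemma~\ref{lem:ako} and \eqref{eq:basic},
\[
2c(s)\le U_0(s)\le11\,G(I,a)+2|z(s)|\le15N.
\]
For every state $r$ of the same node, $G(I,a)\le(2+2B\log N)c(r)+2\|s-r\|$ and $|z(s)|\le c(r)+\|s-r\|$. This gives the bound in Definition~\ref{def:table}.
\end{proof}

\section{Edit Distance}\label{sec:ed}

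We now fix an $A$-table $U$ and build a better table from it.

\subsection{Some Tools from \cite{OAI26}}\label{sec:tools}

The three lemmas in this subsection adapt ideas of \cite{OAI26} to our guarantee and our grids. Their proofs are in Appendix~\ref{app}.

Let $s=(I,a,b)$ be a state of an inner node with children $I_1,\dots,I_M$. Let $g(s)$ be the largest power of two that is at most $\max\{1,U(s)/P\}$. Let $\Gamma(s)$ consist of the shifts that are multiples of $g(s)$ and lie within $4U(s)$ of $a$. Thus $|\Gamma(s)|\le16P+1$. Rounding a shift down to a multiple of $g(s)$ gives a shift, and moves it by at most $U(s)/P$.

A \emph{route} for $s$ is a list $\alpha$ of states $\alpha_i=(I_i,a_i,b_i)$, $1\le i\le M$, with all $a_i,b_i\in\Gamma(s)$. Put
\[
\jump(\alpha)=|a-a_1|+\sum_{i<M}|b_i-a_{i+1}|+|b_M-b|.
\]
Joining paths by horizontal edges shows that
\begin{equation}\label{eq:route}
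c(s)\le\jump(\alpha)+\sum_ic(\alpha_i).
\end{equation}
A route is \emph{tight} if $b_i=a_{i+1}$ for all $i<M$, and $a_1,b_M$ are $a,b$ rounded down to multiples of $g(s)$. All tight routes for $s$ have the same jump, which we denote by $\jump(s)$. It is at most $2U(s)/P$.

For a table $X$, define
\[
\DP[X](s)=\min_\alpha\Big(\jump(\alpha)+\sum_iX(\alpha_i)\Big),
\]
where the minimum is over all routes for $s$. Dynamic programming computes this from $\polylog(n)$ entries of $X$.

Let $X_0=U$ and $X_{t+1}=\min\{X_t,\DP[X_t]\}$, keeping $X_t=\bar c$ at the leaves. The \emph{weight} of a state is
\[
w(s)=\frac1{T_0}\sum_{t=0}^{T_0-1}X_t(s).
\]
By \eqref{eq:route}, $c\le w\le U$. Averaging the inequalities $X_{t+1}(s)\le\jump(\alpha)+\sum_iX_t(\alpha_i)$ over $t<T_0$ gives, for every route $\alpha$,
\begin{equation}\label{eq:bellman}
w(s)\le\frac{U(s)}{T_0}+\jump(\alpha)+\sum_iw(\alpha_i).
\end{equation}

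\begin{definition}
A state $s$ is \emph{open} if it belongs to an inner node and $|z(s)|<(1-\kappa)w(s)$. For an open state put $\rho=z(s)/w(s)$. The \emph{defect} of a tight route $\alpha$ for $s$ is
\[
D(\alpha)=\Big|w(s)-\sum_iw(\alpha_i)\Big|+\sum_i\big|z(\alpha_i)-\rho\,w(\alpha_i)\big|+\frac{2U(s)}{T_0}.
\]
A \emph{regular route} is a tight route for an open state $s$ with $D(\alpha)\le\eta\,w(s)$.
\end{definition}

The first lemma says that a state has essentially one regular route, if it has any.

\begin{lemma}\label{lem:unique}
If $\alpha$ and $\beta$ are regular routes for $s$, then their corresponding shifts differ by at most $3\eta w(s)/\kappa$, and $|w(\alpha_i)-w(\beta_i)|\le8\eta w(s)/\kappa$ for all $i$.
\end{lemma}

The second says that the routes taken by a shortest path have small total defect.

\begin{lemma}\label{lem:tree}
Let $s,r$ be states of the same node, and let $W=A\,c(r)+24\|s-r\|$. There is a subtree rooted at this node, with a state $s_v$ at each of its nodes $v$ and with $s$ at the root, that has the following properties. Each of its nodes is either \emph{terminal}, or has $s_v$ open and has $M$ children whose states form a tight route $\alpha^v$ for $s_v$. Moreover:
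\begin{enumerate}
\item[(i)] the sum of $U(s_v)$ over any antichain is at most $2W$;
\item[(ii)] the sum of $w(s_v)$ over the terminal nodes is at most $c(r)+\|s-r\|+O(W/\ell^2)$;
\item[(iii)] the sum of $D(\alpha^v)$ over the other nodes is $O(H^{3/4}W)$.
\end{enumerate}
\end{lemma}

The third is a bound for online prediction. It uses the optimistic rule of \cite{RS13} with the second-order correction of \cite{SL14}.

\begin{lemma}\label{lem:learn}
Consider a layered graph with $M$ layers of edges, at most $MP^2$ edges, and at least one path from source to sink. Let $\omega_1,\dots,\omega_M>0$. Let $L_0,\dots,L_T$ map the edges to $[-\ell^{-11},0]$, with
\[
\sum_{p=1}^T|L_p(e)-L_{p-1}(e)|\le3\qquad\text{for every edge }e.
\]
For a source-sink path $\beta$ with edges $\beta_1,\dots,\beta_M$, write $L_p(\beta)=\sum_i\omega_iL_p(\beta_i)$. A deterministic algorithm, given $L_0,\dots,L_{p-1}$, computes in $\polylog(n)$ time a distribution $\pi_p$ on these paths such that, for every such path $\alpha$,
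\[
\sum_{p=1}^T\Big(\E_{\beta\sim\pi_p}L_p(\beta)-L_p(\alpha)\Big)\le O(\ell^{-5})\sum_i\omega_i.
\]
The distribution is given as a list and can be sampled with $\lceil\log n\rceil$ random bits.
\end{lemma}

\subsection{Space Efficient Algorithm for Edit Distance}

\begin{definition}
A \emph{cell} is a nonempty set $S$ of at most $P^2$ states of one node, together with a \emph{budget} $\omega$, such that $w(s)\le\omega$ and $\|s-s'\|\le4\lambda\omega$ for all $s,s'\in S$.
\end{definition}

We use two kinds of cells. The \emph{singleton} $\{s\}$ has budget $w(s)$. A \emph{grid cell} has a budget of the form $\omega=k2^e$, where $k$ and $e$ are integers and $1/\lambda\le k<2/\lambda$. Consecutive numbers of this form differ by a factor of at most $1+\lambda$, and $\lambda\omega/2<2^e\le\lambda\omega$.

A grid cell also has a center $(a_0,b_0)$, consisting of two multiples of $2^e$. Let $\gamma$ be the largest power of two that is at most $\max\{1,\omega/(2P)\}$. The cell consists of all states $(I,a,b)$ of its node such that
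\[
w(I,a,b)\le\omega,\qquad|a-a_0|\le2^e,\qquad|b-b_0|\le2^e,\qquad\gamma\mid a,\qquad\gamma\mid b.
\]
There are at most $(8\lambda P+1)^2\le P^2$ such states.

If $s$ has a regular route, we define its \emph{tube} $(S_1,\dots,S_M)$ from the lexicographically first regular route $\alpha$. Here $S_i$ is the grid cell at the $i$-th child with the least budget $\omega_i=k_i2^{e_i}$ satisfying
\[
\omega_i\ge w(\alpha_i)+\lambda w(s)/M.
\]
Its center is obtained by rounding the two shifts of $\alpha_i$ to the nearest multiples of $2^{e_i}$. Tubes depend only on $U$.

\begin{lemma}\label{lem:tube}
If $s$ has a tube, then $\sum_i\omega_i\le(1+3\lambda)w(s)$, and every regular route $\beta$ for $s$ has $\beta_i\in S_i$ for all $i$.
\end{lemma}

\begin{proof}
We have $\sum_i\omega_i\le(1+\lambda)(1+\eta+\lambda)w(s)\le(1+3\lambda)w(s)$.

By Lemma~\ref{lem:unique}, the shifts of $\beta_i$ differ from those of $\alpha_i$ by at most $\lambda^2w(s)/(4M)<2^{e_i}/2$. So they lie within $2^{e_i}$ of the center. The same lemma gives $w(\beta_i)\le w(\alpha_i)+\lambda w(s)/M\le\omega_i$. Finally, $\omega_i\le2U(s)$, so the spacing $\gamma$ of $S_i$ divides $g(s)$.
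\end{proof}

For each pass $p=0,\dots,T$, Algorithm~\ref{alg:refine} defines a shared bound $C_p(S)$ for every cell and an estimate $V_p(S,s)$ for every $s\in S$. We write $Z_p(s)=V_p(\{s\},s)$. The allowed gap between $C_p$ and $V_p$ at height $h$ is $\sigma_h\omega$, where
\[
\sigma_h=7\lambda\big(1+(h\bmod J)\big)\le\ell^{-11}.
\]
For a state $s$ with a tube $(S_1,\dots,S_M)$, the algorithm uses three more quantities.

The first is the value of the tube,
\[
K_p(s)=\jump(s)+\sum_iC_p(S_i).
\]

The second is a sampled estimate $\hat K_p(s)$ of this value. Let $\omega$ be the budget of the cell on which the algorithm is called. For $0\le t\le\log(4M/\lambda)$, say that a cell of a child has \emph{class $t$} if its budget lies in $(2^{-t}\omega,2^{1-t}\omega]$. For each $t$, draw a list $\mathcal L_t$ of $m_t=\lceil\ell^{36}M2^{-t}\rceil$ independent uniform indices from $\{1,\dots,M\}$. Put
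\[
\hat K_p(s)=\jump(s)+\sum_t\frac M{m_t}\sum_{\substack{i\in\mathcal L_t\\ S_i\text{ has class }t}}C_p(S_i).
\]

The third is the value of a guessed route. The tight routes $\beta$ for $s$ with all $\beta_i\in S_i$ are the source-sink paths of a layered graph, whose edges are states. Apply Lemma~\ref{lem:learn} to this graph with the budgets $\omega_i$ and
\[
L_p(e)=\frac{V_p(S_i,e)-C_p(S_i)}{\omega_i}\qquad(e\in S_i).
\]
Draw $\beta$ from $\pi_p$ and put
\[
R_p(s)=\jump(s)+\sum_iV_p(S_i,\beta_i).
\]
Computing $\pi_p$ requires only values from passes before $p$.

For each height we draw the lists $\mathcal L_t$ and the bits for sampling $\pi_p$ once, independently of the other heights. All cells and all passes at that height use these same bits.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{A cell $S$ with budget $\omega$ at height $h$, a state $s\in S$, and a pass $p$.}
\KwOut{The pair $(C_p(S),V_p(S,s))$.}
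\If{$p=0$ or $h=0$}{
  $C\gets\min_{s'\in S}w(s')+4\lambda\omega$\;
  \Return{$(C,\ \min\{w(s),C\})$}\;
}
$C\gets\min\{C_{p-1}(S),\ \min_{s'\in S}\DP[Z_{p-1}](s')+4\lambda\omega\}$\;
$V\gets\min\{V_{p-1}(S,s),\ \DP[Z_{p-1}](s)\}$\;
\If{$J\nmid h$ and some state of $S$ has a tube}{
  among the states of $S$ with a tube, let $s^*$ be the first that minimizes $\hat K_p$\;
  $C\gets\min\{C,\ K_p(s^*)+4\lambda\omega\}$\;
  \lIf{$s$ has a tube}{$V\gets\min\{V,R_p(s)\}$}
}
\Return{$(C,\ \max\{C-\sigma_h\omega,\ \min\{V,C\}\})$}\;
\caption{\textbf{Refine}}\label{alg:refine}
\end{algorithm}

The value $C_p(S)$ does not depend on $s$. To obtain it, we call the algorithm with any state of $S$.

\begin{lemma}\label{lem:inv}
For every outcome of the random choices, the following hold.
\begin{enumerate}
\item[(a)] $C_p(S)-\sigma_h\omega\le V_p(S,s)\le C_p(S)$.
\item[(b)] Both values are nonincreasing in $p$. Also $V_p(S,s)\le w(s)$ and $C_p(S)\le2\omega$.
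\item[(c)] $V_p(S,s)\ge c(s)$.
\item[(d)] If $h,p\ge1$, then $V_p(S,s)\le\DP[Z_{p-1}](s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate, since $\sigma_h\ge4\lambda$. For (b), $C_p\le C_{p-1}$ by definition. Hence $C_p-\sigma_h\omega\le V_{p-1}$ by (a), and so $V_p\le V_{p-1}$. The two upper bounds hold for $p=0$.

We prove (c) by induction on $h$ and then on $p$. By \eqref{eq:route}, (a) and Lemma~\ref{lem:tube}, each of $w(s')$, $\DP[Z_{p-1}](s')$, $K_p(s')$ and $R_p(s')$ is at least $c(s')$. By \eqref{eq:basic}, $c(s')+4\lambda\omega\ge c(s)$ for $s'\in S$. So every candidate for $C$ or $V$ is at least $c(s)$.

For (d), both $V$ and $C-\sigma_h\omega$ are at most $\DP[Z_{p-1}](s)$.
\end{proof}

Parts (a) and (b) show that the functions $L_p$ meet the hypotheses of Lemma~\ref{lem:learn}. Next we show that the clamp in the last line rarely discards a good guess.

\begin{lemma}\label{lem:clamp}
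Suppose that $J\nmid h$, that $p\ge1$, and that $s\in S$ has a tube. Fix the random choices at heights below $h$. Then $V_p(S,s)\le R_p(s)$ with probability at least $1-1/P$.
\end{lemma}

\begin{proof}
Consider any $s'\in S$ with a tube. The cells of this tube have total budget at most $2\omega$. Those that have no class contribute at most $\lambda\omega/2$ to $K_p(s')$.

The sampled sum in $\hat K_p(s')$ is an unbiased estimate of the contribution of the other cells. It is a sum of independent terms in $[0,4\omega/\ell^{36}]$, with mean at most $4\omega$. By Bernstein's inequality, it deviates by more than $\lambda\omega/2$ with probability at most $\exp(-\Omega(\ell^{36}\lambda^2))\le P^{-3}$. So with probability at least $1-1/P$ we have $|\hat K_p(s')-K_p(s')|\le\lambda\omega$ for all such $s'$.

On this event,
\[
C_p(S)\le K_p(s^*)+4\lambda\omega\le K_p(s)+6\lambda\omega.
\]
Whichever route is drawn, Lemmas~\ref{lem:inv}(a) and~\ref{lem:tube} give
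\[
R_p(s)\ge K_p(s)-\sigma_{h-1}(1+3\lambda)\omega\ge C_p(S)-(\sigma_{h-1}+7\lambda)\omega=C_p(S)-\sigma_h\omega.
\]
Thus both terms of the final maximum are at most $R_p(s)$.
\end{proof}

Let $U'(s)$ be the minimum of $\lfloor Z_T(s)\rfloor$ over $O(\log n)$ copies of the construction with independent random bits.

\begin{lemma}\label{lem:stage}
With probability at least $1-n^{-2}$, the table $U'$ is a $(1+A/(4\ell))$-table.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:inv}, $c\le U'\le U$, and $U'=\bar c$ at the leaves. Fix states $s,r$ of the same node, and take $W$ and the subtree from Lemma~\ref{lem:tree}.

Call a nonterminal node $v$ \emph{guided} if $\alpha^v$ is regular and the height of $v$ is not a multiple of $J$. We give each node $v$ a cell $S_v$ containing $s_v$. The children of a guided node get the cells of its tube, which contain their states by Lemma~\ref{lem:tube}. All other nodes get singletons. None of these choices depends on the random bits of this stage. Put
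\[
\Psi(v)=\sum_{p=1}^T\E\,V_p(S_v,s_v).
\]
At a terminal node, $\Psi(v)\le Tw(s_v)$. Now let $v$ have children $v_1,\dots,v_M$.

\emph{Suppose $v$ is guided.} Fix the random choices at smaller heights. This fixes all $L_p$ and $\pi_p$. Since $V_p(S_v,s_v)\le w(s_v)$ always holds, Lemma~\ref{lem:clamp} gives
\[
\E\,V_p(S_v,s_v)\le\E\,R_p(s_v)+w(s_v)/P.
\]
For each route $\beta$ in the tube we have $\sum_iV_p(S_i,\beta_i)=\sum_iC_p(S_i)+L_p(\beta)$, and the sum of the $C_p(S_i)$ does not depend on $\beta$. Apply Lemma~\ref{lem:learn} with the path $\alpha^v$, and then average over the fixed choices. We obtain
\[
\Psi(v)\le\sum_i\Psi(v_i)+\frac{3TU(s_v)}P+O(\ell^{-5})\,w(s_v).
\]

\emph{Suppose $v$ is not guided.} By Lemma~\ref{lem:inv}(d),
\[
V_p(S_v,s_v)\le\frac{2U(s_v)}P+\sum_iZ_{p-1}(s_{v_i}).
\]
Summing over $p$ and using $Z_0\le w$ gives
\[
\Psi(v)\le\sum_i\Psi(v_i)+\frac{2TU(s_v)}P+\sum_iw(s_{v_i}).
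\]
We add up the last term over all such nodes. By Lemma~\ref{lem:tree}(i), the heights divisible by $J$ contribute at most $2WH/J$. If $\alpha^v$ is not regular, then $\sum_iw(s_{v_i})\le w(s_v)+D(\alpha^v)\le2D(\alpha^v)/\eta$. By Lemma~\ref{lem:tree}(iii) and \eqref{eq:params}, these nodes contribute $O(H^{7/8}W)$.

Now sum the inequalities over the subtree. Since $Z_p(s)$ is nonincreasing in $p$,
\[
T\,\E Z_T(s)\le T\sum_{v\text{ terminal}}w(s_v)+O\Big(\frac{THW}P+\frac{HW}{\ell^5}+H^{7/8}W\Big).
\]
Divide by $T\ge H/\ell^3$, and use \eqref{eq:params} and Lemma~\ref{lem:tree}(ii). This gives
\[
\E Z_T(s)\le c(r)+\|s-r\|+O(W/\ell^2).
\]
The variable $Z_T(s)-c(s)$ is nonnegative, and $c(s)\ge c(r)-\|s-r\|$. By Markov's inequality, with probability at least $1/2$,
\[
Z_T(s)\le c(r)+3\|s-r\|+\frac W{4\ell}\le\Big(1+\frac A{4\ell}\Big)c(r)+24\|s-r\|.
\]
There are polynomially many pairs $(s,r)$, so the lemma follows by a union bound.
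\end{proof}

Start from $U_0$ and apply this construction $\ell^2$ times with fresh random bits. Call the last table $U_*$. Since $B\log n=2^{O(\ell^2)}$, Lemmas~\ref{lem:seed} and~\ref{lem:stage} show that, with probability at least $1-1/n$, all stages succeed and $U_*$ is a $(1+1/\ell)$-table. We assume this event from now on. Outside it, we simply stop the algorithm if it exceeds its time or space bound.

\begin{lemma}\label{lem:resources}
Any entry at height $h$ of any of these tables can be evaluated in $M^h\ell^{O(H)}$ time and $\polylog(n)$ space. The total number of random bits is $\polylog(n)$.
\end{lemma}

\begin{proof}
Give $U_0$ \emph{rank} $0$. Then give consecutive ranks, stage by stage, to $X_1,\dots,X_{T_0-1}$, to $w$, to passes $0,\dots,T$ of \textbf{Refine}, and to $U'$. The largest rank is
\[
k_*=O\big(\ell^2(T_0+T)\big)=O(H/\ell).
\]

An entry of positive rank makes at most $Q=\polylog(n)$ calls of smaller rank, at its own height or below. This covers listing the states of cells, finding their tubes, running the dynamic programs and computing $\pi_p$. To find a first regular route, we store the weights of the relevant child states and enumerate the tight routes. This takes $P^{O(M)}=2^{O(H)}$ time and $\polylog(n)$ space. All other local work takes $\polylog(n)$ time. Table values are dyadic rationals with $O(\log n)$ bits.

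Only \textbf{Refine} makes calls of the same rank, and these go to height $h-1$. It makes $M$ calls for $K_p(s^*)$ and $M$ calls for $R_p(s)$. For the estimates $\hat K_p$, it evaluates each distinct sampled cell once and stores the result. We count these cells.

Fix a child and a class $t$. The class contains $O(1/\lambda)$ budgets, and for each of them $2^e=\Omega(\lambda2^{-t}\omega)$. Let $\alpha$ be a regular route for a state of $S$. Then $\sum_i|z(\alpha_i)|\le\sum_iw(\alpha_i)\le2\omega$ and $\jump(\alpha)\le D(\alpha)\le\omega$. As $S$ has diameter at most $4\lambda\omega$, all shifts of all such routes lie in one interval of length $O(\omega)$. This leaves $O(2^t/\lambda)$ choices for the first coordinate of the center. Since $|z(\alpha_i)|\le\omega_i$, there are then $O(1/\lambda)$ choices for the second. The number of sampled cells is therefore at most
\[
\sum_tm_t\cdot O(2^t/\lambda^3)=M\ell^{O(1)}.
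\]
So a call makes at most $MQ'$ calls of the same rank, where $Q'=\ell^{O(1)}$.

Let $F(h,k)$ be the largest time for an entry of height at most $h$ and rank at most $k$. For some $F_0=2^{O(H)}$ we have $F(h,0)\le F_0M^h$ and
\[
F(h,k)\le MQ'\,F(h-1,k)+Q\,F(h,k-1)+F_0,
\]
where the first term is absent if $h=0$. By induction, $F(h,k)\le F_0(2MQ')^h(4Q)^k$. Since $\log Q=O(\ell)$, we have $(4Q)^{k_*}=2^{O(H)}$. This proves the time bound.

Every call lowers the height or the rank, until it reaches \textbf{Test}. Hence the recursion has depth $O(\log n)$, and each level stores $\polylog(n)$ bits. Finally, we keep $\polylog(n)$ random bits for each stage, copy and height.
\end{proof}

By Lemma~\ref{lem:walk}, the entry of $U_*$ for the root state with shifts $0$ and $|y|-|x|$ is a $(1+\eps)$-approximation of $d(x,y)$. It remains to find an alignment.

\subsection{Output the Sequence}

\begin{lemma}\label{lem:output}
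For a state $s$ of the root, a path for $s$ of cost at most $U_*(s)$ can be generated edge by edge in $M^H\ell^{O(H)}$ time and $\polylog(n)$ space.
\end{lemma}

\begin{proof}
Regard $C_p(S)$ as an entry for each state of $S$. By the definitions and Lemma~\ref{lem:tube}, every entry for a state $s$, other than an entry of $U_0$, is at least one of the following quantities. Evaluating the entry reveals which.
\begin{enumerate}
\item $\|s-s'\|$ plus another entry for a state $s'$ of the same node. That entry has smaller rank, unless we pass from $V_p$ to $C_p$.
\item $\|s-s'\|+\jump(\alpha)$ plus a sum of entries for $\alpha_1,\dots,\alpha_M$, where $\alpha$ is a route for a state $s'$ of the same node.
\end{enumerate}
For $w(s)$ we use $w\ge X_{T_0-1}$. For $U'$ we use the value before rounding down. This is harmless because path costs and the entries of $U_0$ are integers.

We follow these explanations, processing the children from left to right in the second case. Suppose we reach an entry $U_0(s)$. At a leaf, we generate a path of cost at most $\bar c(s)$. At an inner node with $U_0(s)=0$, we generate the free diagonal path. Otherwise we continue with the entry $U_*(s)$, which satisfies
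\[
U_*(s)\le(1+1/\ell)c(s)\le\tfrac34U_0(s).
\]
The next entry of $U_0$ reached at this node is at most $U_*(s)$. So we restart only $O(\log n)$ times at any node.

We join consecutive pieces by horizontal edges. By the triangle inequality, these edges cost no more than the jumps and endpoint changes charged above. By induction, the path generated for an entry costs at most its value.

At each node we evaluate $O(k_*\log n)$ entries, and there are $M^{H-h}$ nodes at height $h$. The time bound follows from Lemma~\ref{lem:resources}. Apart from the space for one evaluation, we store one route and its entries for each ancestor of the current node.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ed}]
Take $\tau=1$. Apply Lemma~\ref{lem:output} to the root state with shifts $0$ and $|y|-|x|$, and convert the path by Lemma~\ref{lem:walk}. The alignment costs at most $(1+1/\ell)\ed(x,y)\le(1+\eps)\ed(x,y)$. Since $M^H\le Mn$ and $H=O(\log n/\log\log n)$, the time is $n^{1+O(\log\ell/\log\log n)}$, as claimed.
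\end{proof}

\section{Longest Common Subsequence}\label{sec:lcs}

\begin{proof}[Proof of Theorem~\ref{thm:lcs}]
Run the same algorithm with $\tau=2$. After the padding is erased, output the symbols that the alignment pairs with equal symbols. An alignment of cost $k$ has exactly $(|x|+|y|-k)/2$ such pairs. Since $k\le(1+\eps)d(x,y)$, the output has length at least
\[
\lcs(x,y)-\frac\eps2\,d(x,y)\ge\lcs(x,y)-\eps\,(n-\lcs(x,y)).\qedhere
\]
\end{proof}

\section{Discussion and Open Problems}\label{sec:open}

Restricting the space to $\polylog(n)$ does not raise the exponent of the randomized time needed to approximate edit distance within $1+\eps$. Several questions are not answered here.
\begin{enumerate}
\item The algorithms of \cite{CJLZ20} are deterministic, and ours is not. Can a deterministic algorithm achieve some constant factor in truly subquadratic time and small space? For LCS, sufficiently accurate deterministic algorithms are known to imply circuit lower bounds \cite{AB17}.
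\item Can the space be reduced to $O(\log n)$ while the time stays almost linear?
\item Theorem~\ref{thm:lcs} is not a multiplicative approximation when the LCS is short. What is the best running time for such an approximation in polylogarithmic space? The same can be asked for the longest increasing subsequence.
\end{enumerate}

\appendix

\section{Proofs of the Tools in Sections~\ref{sec:seed} and~\ref{sec:ed}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:ako}]
The Lipschitz property follows from the definition, and choosing $a'=a$ throughout gives $G\le2|I|$. For the lower bound, move horizontally from $a$ to the optimal $a'$, cross the parts by induction, and move back.

For the upper bound, fix a shortest path for $(I,a,b)$. Let $(i,a_i)$ be its first vertex with first coordinate $i$. For an interval $I'=(i,i']$ of the decomposition, put $a(I')=a_i$, and let $c(I')$ be the cost of the subpath from $(i,a_i)$ to $(i',a_{i'})$.

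If $|I'|=1$, then $G(I',a(I'))\le2c(I')$, because a subpath of cost zero is a single free diagonal edge. Otherwise each part $I'_k$ has $|a(I'_k)-a(I')|\le c(I')$, and so
\[
G(I',a(I'))\le\sum_kG(I'_k,a(I'))\le\sum_kG(I'_k,a(I'_k))+2B\,c(I').
\]
There are at most $\log N$ levels, and on each level the numbers $c(I')$ add up to at most $c(I,a,b)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unique}]
Write $w=w(s)$ and $u_i(\alpha)=\sum_{j\le i}w(\alpha_j)$. For $1\le i<M$, let $\Delta_i$ be the distance between the shifts of $\alpha$ and $\beta$ after the $i$-th child.

The route $(\alpha_1,\dots,\alpha_i,\beta_{i+1},\dots,\beta_M)$ has jump at most $2U(s)/P+\Delta_i$. Since $2/P\le1/T_0$, inequality \eqref{eq:bellman} gives
\[
w\le\frac{2U(s)}{T_0}+\Delta_i+u_i(\alpha)+u_M(\beta)-u_i(\beta).
\]
Thus $u_i(\beta)-u_i(\alpha)\le\Delta_i+D(\beta)$. By symmetry,
\[
|u_i(\alpha)-u_i(\beta)|\le\Delta_i+\eta w.
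\]
Both routes start at the same shift. Over the first $i$ children, the shift of $\alpha$ changes by $\rho\,u_i(\alpha)$ up to an error of $\eta w$, and likewise for $\beta$. Since $|\rho|\le1-\kappa$,
\[
\Delta_i\le(1-\kappa)(\Delta_i+\eta w)+2\eta w.
\]
Hence $\Delta_i\le3\eta w/\kappa$ and $|u_i(\alpha)-u_i(\beta)|\le4\eta w/\kappa$. The last bound also holds for $i=0$ and $i=M$. Taking differences of consecutive prefix sums finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
Fix a shortest path for $r$ and cut it at one vertex on each block boundary. This gives a state $r_v$ at every descendant $v$, and $c(r_v)$ is the sum of the costs of its children.

We define $s_v$ from the top down, and write $\delta_v=\|s_v-r_v\|$. The node $v$ is terminal if $s_v$ is not open or if $\delta_v>U(s_v)$. Otherwise, let $\alpha^v$ be the tight route whose interior shifts are those of the path, rounded down to multiples of $g(s_v)$. These shifts belong to $\Gamma(s_v)$. Indeed, $c(r_v)\le c(s_v)+\delta_v\le2U(s_v)$, so they lie within $c(r_v)+\delta_v+U(s_v)/P\le4U(s_v)$ of the first shift of $s_v$. The children $v_i$ satisfy
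\begin{equation}\label{eq:offset}
\sum_i\delta_{v_i}\le\delta_v+2MU(s_v)/P.
\end{equation}

\emph{Part (i).} Put $W_v=A\,c(r_v)+24\delta_v$, so that $U(s_v)\le W_v$. By \eqref{eq:offset}, $\sum_iW_{v_i}\le(1+48M/P)W_v$. The sum over an antichain is therefore at most $(1+48M/P)^HW\le2W$. In particular, the sum of $U(s_v)$ over all nonterminal nodes is at most $2HW$.

\emph{Part (ii).} Every terminal node satisfies
\[
w(s_v)\le c(r_v)+\delta_v+\kappa w(s_v).
\]
This is clear if $\delta_v>U(s_v)$. Otherwise $v$ is a leaf or $|z(s_v)|\ge(1-\kappa)w(s_v)$. In both cases $w(s_v)\le c(s_v)+\kappa w(s_v)$, and we apply \eqref{eq:basic}.

Now sum over the terminal nodes. The costs $c(r_v)$ add up to $c(r)$. By \eqref{eq:offset}, the $\delta_v$ add up to at most $\|s-r\|+4MHW/P$. The remaining terms add up to at most $2\kappa W$.

\emph{Part (iii).} For a nonterminal node $v$, abbreviate $w_i=w(s_{v_i})$ and $z_i=z(s_{v_i})$, and let $\rho_v=z(s_v)/w(s_v)$. Put
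\[
d_v=\sum_iw_i-w(s_v),\qquad j_v=z(s_v)-\sum_iz_i.
\]
Then $|j_v|\le2U(s_v)/P$, and \eqref{eq:bellman} gives $d_v\ge-2U(s_v)/T_0$. The sum of the $d_v$ telescopes and is at most $2W$. Hence
\[
\sum_v|d_v|\le2W+8HW/T_0=O(\sqrt H\,W).
\]

Let $\phi=z^2/w$, and read all quotients $0/0$ as $0$. Since $|z|\le w$, we have $0\le\phi\le w$. Expanding the square gives
\[
\sum_i\frac{(z_i-\rho_vw_i)^2}{w_i}=\sum_i\phi(s_{v_i})-\phi(s_v)+2\rho_vj_v+\rho_v^2d_v.
\]
When we sum over $v$, the terms $\phi$ telescope to at most $2W$, so the total is $O(\sqrt H\,W)$. Also $\sum_v\sum_iw_i\le2HW$. By the Cauchy--Schwarz inequality,
\[
\sum_v\sum_i|z_i-\rho_vw_i|=O(H^{3/4}W).
\]
The other two terms of the defect add up to $O(\sqrt H\,W)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:learn}]
Let $E$ be the edge set, $\Omega=\sum_i\omega_i$ and $\zeta=\ell^6$. For a path $\beta$, let $\chi_\beta$ be the probability vector on $E$ with mass $\omega_i/\Omega$ on $\beta_i$. Let $\mathbf u$ be the uniform probability vector, and let $\mathcal K$ be the convex hull of the vectors $(\chi_\beta+\mathbf u)/2$.

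Put $\Delta_p=L_p-L_{p-1}$ and $\Lambda_p=\sum_{j=1}^p(L_j+\zeta\Delta_j^2)$, where squares are taken coordinatewise. Define
\[
\Phi(\Lambda)=\min_{f\in\mathcal K}\Big(\langle f,\Lambda\rangle+\frac1\zeta\sum_ef(e)\ln f(e)\Big),
\]
and let $f_p$ be the minimizer for $\Lambda=\Lambda_{p-1}+L_{p-1}$. It depends only on $L_0,\dots,L_{p-1}$.

Since $f_p$ is feasible for $\Phi(\Lambda_{p-1})$,
\[
\Phi(\Lambda_{p-1}+L_{p-1})\ge\Phi(\Lambda_{p-1})+\langle f_p,L_{p-1}\rangle.
\]
By first-order optimality, the objective that $f_p$ minimizes exceeds its minimum at any $f\in\mathcal K$ by at least $\mathrm{KL}(f\|f_p)/\zeta$. Minimizing over all probability vectors $f$, we get
\begin{align*}
\Phi(\Lambda_p)-\Phi(\Lambda_{p-1}+L_{p-1})
&\ge\min_f\Big(\langle f,\Delta_p+\zeta\Delta_p^2\rangle+\frac1\zeta\mathrm{KL}(f\|f_p)\Big)\\
&=-\frac1\zeta\ln\big\langle f_p,\exp(-\zeta\Delta_p-\zeta^2\Delta_p^2)\big\rangle\ \ge\ \langle f_p,\Delta_p\rangle.
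\end{align*}
The last step uses $\exp(-t-t^2)\le1-t$ for $|t|\le1/2$, and then $-\ln(1-t)\ge t$. Adding the two inequalities gives $\langle f_p,L_p\rangle\le\Phi(\Lambda_p)-\Phi(\Lambda_{p-1})$.

Every edge satisfies $\sum_p\Delta_p(e)^2\le3\ell^{-11}$, and $\Phi(0)\ge-\zeta^{-1}\ln|E|$. For $f^*=(\chi_\alpha+\mathbf u)/2$ we have $\Phi(\Lambda_T)\le\langle f^*,\Lambda_T\rangle$. Therefore
\[
\sum_{p=1}^T\langle f_p-f^*,L_p\rangle\le3\zeta\ell^{-11}+\frac{\ln|E|}\zeta=O(\ell^{-5}).
\]
Suppose $f_p=\E_{\beta\sim\pi_p}(\chi_\beta+\mathbf u)/2$. Then the uniform parts cancel, and multiplying by $2\Omega$ gives the bound in the lemma.

It remains to approximate $f_p$. We use the convergence bound for the Frank--Wolfe method \cite[Theorem~1]{Jag13}. Consider a convex function with $b$-Lipschitz gradient on a polytope of diameter $O(1)$. After $k$ iterations, the method gives a convex combination of at most $k+1$ vertices whose value is within $O(b/k)$ of the minimum. Each iteration minimizes a linear function over the polytope, and an additive error of $O(b/k)$ is allowed in this step.

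All coordinates in $\mathcal K$ are at least $1/(2|E|)$, so we may take $b=2|E|$. A linear minimization over $\mathcal K$ is a shortest path computation in the layered graph, for which gradients with $O(\log n)$ bits of precision suffice. So in $\polylog(n)$ time we reach objective error $1/(\zeta P^2)$. By the first-order inequality above and Pinsker's inequality, the resulting point is within $O(1/P)$ of $f_p$ in $\ell_1$ distance.

Let $\pi_p$ be the corresponding distribution on paths, with its probabilities rounded to multiples of $2^{-\lceil\log n\rceil}$. The two approximations add $O(T\Omega/P)=O(\ell^{-5}\Omega)$ to the bound.
\end{proof}

\end{document}
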